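\documentclass[12pt,reqno]{amsart}
\usepackage[paper=a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\rd}{\mathrm d}
\newcommand{\ri}{\mathrm i}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sT}{\mathsf T}
\newcommand{\sN}{\mathsf N}
\newcommand{\sC}{\mathsf C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
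\DeclareMathOperator{\supp}{supp}

\title[Vertex Concentration]{Vertex Concentration in Rotating Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a flat torus, fast rotation keeps solutions of the three-dimensional Navier-Stokes equations regular, with bounds independent of the rotation rate $\Om$. We prove that in a container it can have the opposite effect. The container may be any convex polyhedron with a unique lowest point, such as almost every tilted box. Fix the viscosity and any initial datum, however small and smooth, outside a closed subspace of infinite codimension. Then, for any $\kappa>0$, every Leray solution sends a fixed fraction of its energy into a ball of radius $\Om^{-2/5+\kappa}$ within $O(\log\Om)$ rotation periods, and all its Serrin norms grow like a power of $\Om$. In terms of the Rossby number $\ep$ and the Ekman number $E$, the threshold for this behaviour is $\ep=E^{5/4}$ up to a logarithm. Below the threshold, solutions are globally regular. The Serrin norms are also unbounded in a generic convex container, which has no corner at all. The proofs use no symmetry of the container and no regularity of the solution.
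\end{abstract}

\maketitle

\section{\bf Introduction}

We study whether the regularising effect of fast rotation survives the passage from a periodic domain to a container. On a torus, this effect rests on the scarcity of resonant and near resonant interactions among inertial waves \cite{BMN,CS}. In a container, reflection also changes the length of a wave. We show that in almost every tilted box, this second effect drives an arbitrarily slow and smooth flow to an arbitrarily high local Reynolds number, and we find the size of initial data at which this begins.

A {\bf container} is a bounded Lipschitz domain $D\subset\bR^3$ with connected boundary. With $\sJ U:=e_3\times U$, the rotating Navier-Stokes (RNS) equations in $D$ are
\begin{equation}\label{NS}
\pa_tU+U\cdot\nabla U+\nabla P=\Om\sJ U+\mu\Delta U,\qquad\nabla\cdot U=0,\qquad U(0)=Mu_0,
\end{equation}
with rotation rate $\Om>0$, viscosity $\mu\ge0$, amplitude $M>0$ and profile $u_0$. Introduce the Rossby number, the Ekman number and the rescaled solution,
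\[
\ep:=M/\Om,\qquad E:=\mu/\Om,\qquad u(\tau):=M^{-1}U(\tau/\Om).
\]
Let $\cD$ be the space of smooth, div-free fields with compact support in $D$, and let $H$ and $V$ be its closures in $L^2$ and $H^1$. We write $\|\cdot\|$ and $\ip{\cdot,\cdot}$ for the $L^2$ norm and inner product.

\begin{definition}\label{def:sol}
An {\bf energy solution} is a weakly continuous map $u:[0,\infty)\to H$ with $u(0)=u_0$ and $\|u(\tau)\|\le\|u_0\|$, such that
\begin{equation}\label{weak}
\ip{u,\psi}\Big|_{\tau_1}^{\tau_2}=\int_{\tau_1}^{\tau_2}\ip{u,(\pa_\tau-\sJ)\psi}+E\ip{u,\Delta\psi}+\ep\ip{u\otimes u,\nabla\psi}\,\rd\tau
\end{equation}
for $0\le\tau_1<\tau_2$ and all smooth, div-free $\psi(\tau,x)$ supported in a fixed compact subset of $D$. For $E>0$, it is a {\bf no-slip Leray solution} if also $u\in L^2(0,\infty;V)$ and $\|u(\tau)\|^2+2E\int_0^\tau\|\nabla u\|^2\le\|u_0\|^2$ for all $\tau$. We use the same names for $U$.
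\end{definition}

No-slip Leray solutions exist for every $u_0\in H$. Energy solutions are only required to be tangent to the wall. They include Leray solutions with dissipative slip conditions, as well as weak solutions of the rotating Euler equations whose energy does not exceed its initial value.

We say that $D$ has a {\bf vertex} if, after a translation, it coincides near the origin with a cone
\[
\sC:=\big\{x_3\,(y,1)\,:\,x_3>0,\ y\in\Sigma\big\},\qquad\emptyset\ne\Sigma\subset\bR^2\ \text{ bounded, open and convex}.
\]
Every convex polyhedron with a unique lowest point has a vertex. So does any box with no horizontal edge, and any tank with a conical dimple in its floor, however shallow. Put $D_r:=\sC\cap\{x_3<r\}$. For small $r$, this is a subset of $D$ with diameter $O(r)$.

We now state the main results. In the first, the quantities $\ep r^{-5/2}$ and $Er^{-2}$ are the local Rossby and Ekman numbers of a flow whose energy lies in $D_r$. Concentration continues for as long as both are small.

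\begin{theorem}[{\bf Concentration at a vertex}]\label{thm:conc}
Let $D$ have a vertex. There is a closed subspace $\cK\subset H$ of infinite codimension with the following property. For each $u_0\in H\backslash\cK$ there are constants $c,C,r_0>0$, depending only on $D$ and $u_0$, such that if $0<r<r_0$ and
\begin{equation}\label{hyp}
\big(\ep r^{-5/2}+Er^{-2}\big)\log^8(1/r)\le1,
\end{equation}
then {\bf every} energy solution satisfies
\begin{equation}\label{conc1}
\int_0^{C\log(1/r)}\!\!\int_{D_r}|u|^2\,\rd x\,\rd\tau\ge c.
\end{equation}
Moreover, given $\kappa\in(0,1)$ and with constants that also depend on $\kappa$, there is a time $T\le C\log(1/r)$ at which
\begin{equation}\label{conc2}
\int_{D_{r^{1-\kappa}}}|u(T)|^2\,\rd x\ge c\,\|u_0\|^2.
\end{equation}
For any $\kappa,\theta\in(0,1)$ there is $u_0\in\cD\backslash\cK$ for which \eqref{conc2} holds with $c=\theta$.
\end{theorem}

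The proof is in \S\ref{ss:conc}. Since $\cK$ is a proper closed subspace, the admissible profiles are open and dense in each of $\cD$, $V$ and $H$.

Regularity of Navier-Stokes flows is measured by the scale-invariant Serrin norms
\[
\cS_p(U):=\mu^{\frac1q-1}\,\|U\|_{L^q(0,\infty;L^p(D))},\qquad\frac2q+\frac3p=1,\quad3\le p\le\infty,
\]
which are defined for $\mu>0$ and play the role of a local Reynolds number.

\begin{theorem}[{\bf Failure of uniform bounds}]\label{thm:fail}
Let $D$ have a vertex and let $u_0\in H\backslash\cK$. There are $c,\ep_0>0$ such that, for $E^{5/4}\le\ep\le\ep_0$, every energy solution satisfies
\begin{align}
\label{serrin}\cS_p(U)&\ge c\,\big(\ep^{4/5}/E\big)^{1-\frac1q}\,|\log\ep|^{-8}&&(\mu>0,\ 3\le p\le\infty),\\
\label{sob}\sup_{t>0}\|U(t)\|_{H^\alpha}&\ge c\,M\ep^{-2\alpha/5}\,|\log\ep|^{-6}&&(0<\alpha\le1).
\end{align}
Every no-slip Leray solution also satisfies $\|\nabla U\|_{L^\infty_{t,x}}\ge c\,\Om\,|\log\ep|^{-13}$.

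In particular, for fixed $M>0$ and $\mu>0$, and all large $\Om$,
\[
\cS_p(U)\ge c'\,\Om^{\frac15(1-\frac1q)}(\log\Om)^{-8}\longrightarrow\infty.
\]
\end{theorem}

For small smooth data at $\Om=0$, the Serrin norms are small. For small smooth data on a torus, they are small uniformly in $\Om$. The growth above is therefore a joint effect of rotation and geometry. It differs from that of an Ekman layer, which enlarges derivatives of the velocity but not its amplitude. Note also that the velocity gradient reaches the size of the background rotation, up to a logarithm, however small the initial Rossby number.

The exponent $\frac54$ in Theorem \ref{thm:fail} cannot be improved.

\begin{theorem}[{\bf Sharp threshold}]\label{thm:thr}
\leavevmode
\begin{itemize}
\item[(i)] For any container $D$ there are $c_D,C_D>0$ with the following property. If $u_0\in V$, $\|u_0\|\le1$, $\|\nabla u_0\|^2\le2/E$ and $\ep\le c_DE^{5/4}$, then the no-slip Leray solution is unique and globally strong, and $\cS_p(U)\le C_D\,\ep E^{-5/4}$ for $3\le p\le6$.
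\item[(ii)] If $D$ has a vertex, $u_0\in H\backslash\cK$ and $E^{5/4}|\log E|^{22}\le\ep\le\ep_0$, then $\cS_p(U)\to\infty$ as $E\to0$, uniformly over all energy solutions, for every $3\le p\le\infty$.
\end{itemize}
\end{theorem}

Part (i) is a short energy estimate, and the substance of the theorem is that it is optimal. The proofs of Theorems \ref{thm:fail} and \ref{thm:thr} are in \S\ref{ss:thr}.

Finally, the phenomenon does not need an actual corner. Bounded open convex sets form a Baire space under the Hausdorff distance, and a generic one is strictly convex with $C^1$ boundary \cite{Klee}.

\begin{theorem}[{\bf Generic convex containers}]\label{thm:gen}
Fix $\mu>0$ and $3\le p\le\infty$. For a residual set of convex containers $D$, and in each of them for a residual set of data $U(0)\in V$,
\[
\limsup_{\Om\to\infty}\ \inf_U\ \cS_p(U)=\infty,
\]
where the infimum is over no-slip Leray solutions of \eqref{NS}.
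\end{theorem}

The proof is in \S\ref{ss:gen}.

\begin{remark}
These results do not produce a singularity. They show that the uniform estimates on which the periodic theory rests are false in most convex containers, even for small data. Whether such estimates hold in every container with $C^\infty$ boundary is not settled here.
\end{remark}

\subsection{Literature}

Global regularity under fast rotation on tori of all aspect ratios is due to Babin, Mahalov and Nicolaenko \cite{BMN}; see also \cite{CDGG}, which treats the whole space as well. Kishimoto and Yoneda \cite{KY} obtained $H^1$ bounds on the cubic torus that are independent of $\Om$ and polynomial in $\mu^{-1}$. Cheng and Sakellaris \cite{CS} replaced exact resonances by near resonances, and obtained estimates that depend smoothly on the aspect ratios. Their emphasis on finite parameters and on robustness with respect to the domain is the starting point of this article. For small data in the whole space, global solvability holds uniformly in $\Om$; see e.g.\ \cite{GIMS}. Flat horizontal walls are studied in \cite{GM,CDGG}.

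Focusing of inertial waves is a classical subject in linear theory. Greenspan \cite{Gr} observed that a circular cone traps waves at its apex, and Beardsley \cite{Bea} studied this in the laboratory. Wu, Welfert and Lopez \cite{WWL} investigated focusing numerically in a cube that rotates about a diagonal. Troitskaya proved the existence of continuous spectrum in certain domains with edges and conical points \cite{Tr94}, and studied localisation of energy in a basin with a sloping wall \cite{Tr16}. Wave attractors in two dimensions \cite{ML} have been analysed by microlocal methods in \cite{CSR,DWZ}, and by Li \cite{Li} in domains with corners. These rigorous results concern linear waves. We are not aware of an earlier result on the Navier-Stokes equations at a point attractor, nor of an analysis of focusing at a three-dimensional vertex of general cross-section.

Theorem \ref{thm:thr} is a transition threshold for solid-body rotation, in the spirit of the threshold problem for Couette flow \cite{BGM}. Here transition means the loss of bounds in scale-invariant norms.

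We use several known devices: the Mellin transform on a cone, a div-curl argument \cite{Tar}, Cook's method and Kato smoothness from scattering theory \cite{RS}, and a comparison of minimisers with their translates in the style of Savar\'e \cite{Sav}.

\subsection{Outline}

In \S\ref{s:mot} we explain the scaling and pass to coordinates in which the cone is a cylinder. In \S\ref{s:disp} we find a family of waves that travel down this cylinder. Variables cannot be separated on a general cross-section, so we construct the waves variationally. They may be singular along the edges and they slip along the wall, but their extremal property lets us replace them by smooth, compactly supported fields at a small cost.

In \S\ref{s:pack} we turn the resulting wave packets into test functions. We never approximate the solution itself, which is why the energy bound is all that we need to know about it. The main theorems are proved in \S\ref{s:main}. Appendix \ref{s:app} contains a compactness lemma for varying containers.

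\section{\bf Motivation for Conical Coordinates}\label{s:mot}

The following heuristic is not used in the proofs. Inertial waves of length $r$ have group velocity of order $\Om r$. A wave that fills $D_r$ and moves towards the vertex therefore halves its size in a bounded number of rotation periods. Its energy is conserved, so its velocity is $Mr^{-3/2}$ and its Reynolds number $Mr^{-1/2}/\mu$ increases. The process is stopped by nonlinearity at $r=\ep^{2/5}$ or by viscosity at $r=E^{1/2}$. Nonlinearity comes first exactly when $\ep>E^{5/4}$.

We write $A\lesssim B$ for $A\le CB$, where $C$ never depends on $\ep$, $E$, $r$, time, the solution, or the parameter $\delta$ introduced below. Inner products of complex fields are linear in the first argument.

\subsection{The linear evolution}

Let $\cP$ be the orthogonal projection onto $H$, and let $\cL:=\cP\sJ\cP$. This operator is bounded and skew-adjoint, so $e^{\tau\cL}$ is a group of isometries of $H$. It describes the solution on bounded intervals of $\tau$.

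\begin{lemma}\label{lem:lin}
Fix $u_0,\phi\in H$ and $\tau_0\ge0$. Then $\ip{u(\tau_0),\phi}\to\ip{e^{\tau_0\cL}u_0,\phi}$ as $(\ep,E)\to0$, uniformly over all energy solutions.
\end{lemma}

\begin{proof}
Take any sequence of energy solutions with $(\ep,E)\to0$. By \eqref{weak}, their pairings with a fixed $\varphi\in\cD$ are uniformly Lipschitz in $\tau$. A subsequence therefore converges weakly in $H$ for every $\tau$. The limit $v$ satisfies $\ip{v(\tau),\varphi}=\ip{u_0,\varphi}+\int_0^\tau\ip{\cL v,\varphi}$ for all $\varphi\in\cD$. Hence $v(\tau)=e^{\tau\cL}u_0$.
\end{proof}

\subsection{A potential for div-free fields}

On $\sC$ we use the coordinates $s=-\log x_3$ and $y=(x_1,x_2)/x_3$, so that the vertex is at $s=+\infty$. To a field $w$ we associate
\[
w^\sharp(s,y):=x_3^{3/2}\,w(x).
\]
Since $\rd x=x_3^3\,\rd s\,\rd y$, the map $w\mapsto w^\sharp$ is unitary from $L^2(\sC)$ to $L^2(\bR\times\Sigma)$. It commutes with $\sJ$. Write $w^\sharp=(Y+yW,\,W)$, where $Y$ has two components and $W$ is scalar. The chain rule gives
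\begin{equation}\label{div}
x_3^{5/2}\,\nabla\cdot w=\dv Y-(\pa_s-\tfrac12)W,
\end{equation}
where $\dv$ always acts in $y$. For a $\bC^2$-valued function $F(s,y)$, define
\[
\sT F:=\Big((\pa_s-\tfrac12)F+y\dv F,\ \dv F\Big).
\]
By \eqref{div}, any field with $w^\sharp=\sT F$ is div-free. For a function $\chi(s)$ we have
\begin{equation}\label{leib}
\sT(\chi F)=\chi\,\sT F+\chi'\,(F,0).
\end{equation}

Let $X$ be the closure of $C_c^\infty(\Sigma;\bC^2)$ in the norm $\|F\|_X^2=\|F\|^2+\|\dv F\|^2$. Elements of $X$, extended by zero, have divergence in $L^2(\bR^2)$. Fix $s_0$ so large that the closure of $D_{e^{-s_0}}$ lies in an open set where $D$ and $\sC$ coincide.

\begin{lemma}\label{lem:pot}
For each $w\in H$ there is $G\in L^2(s_0,\infty;X)$, with $\pa_sG\in L^2$, such that $w^\sharp=\sT G$ for $s>s_0$ and
\begin{equation}\label{pot}
\|G\|_{L^2((\sigma,\infty)\times\Sigma)}\lesssim\|w\|_{L^2(D_{e^{-\sigma}})},\qquad\text{uniformly in }\sigma\ge s_0.
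\end{equation}
\end{lemma}

\begin{proof}
First let $w\in\cD$. With $Y,W$ as above, put
\[
G(s):=-\int_s^\infty e^{(s-s')/2}\,Y(s')\,\rd s'.
\]
Then $G(s)\in C_c^\infty(\Sigma)$ and $(\pa_s-\frac12)G=Y$. By \eqref{div} we also have $\dv G=W$, so $\sT G=w^\sharp$. Young's inequality gives \eqref{pot}. The same identities bound $\pa_sG$ and $\dv G$ in $L^2$, and the general case follows by density.
\end{proof}

Note that \eqref{pot} involves only the part of $w$ that is closer to the vertex.

\section{\bf The Dispersion Relation of a Cone}\label{s:disp}

For $k\in\bR$ and $F\in X$, we have $\sT(e^{\ri ks}F)=e^{\ri ks}\,\sT_kF$, where
\[
\sT_kF:=\Big((\ri k-\tfrac12)F+y\dv F,\ \dv F\Big).
\]
Define the Hermitian forms
\[
m_k(F,F'):=\ip{\sT_kF,\sT_kF'},\qquad j_k(F,F'):=\ip{-\ri\,\sJ\,\sT_kF,\sT_kF'}.
\]
We write a single argument when $F=F'$. The form $m_k(F)$ is equivalent to $\|F\|_X^2$, locally uniformly in $k$, and $|j_k(F)|\le m_k(F)$. The highest frequency at wavenumber $k$ is
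\[
\om(k):=\sup_{0\ne F\in X}\frac{j_k(F)}{m_k(F)}.
\]
Thus
\[
g_k:=\om(k)\,m_k-j_k\qquad\text{satisfies}\qquad0\le g_k(F)\le2m_k(F).
\]

\subsection{A travelling branch}

\begin{lemma}\label{lem:cpt}
The Hermitian form $Q(F):=-\ri\int_\Sigma(F_1\overline{F_2}-F_2\overline{F_1})\,\rd y$ is compact on $X$.
\end{lemma}

\begin{proof}
Extend $F$ by zero, and split its Fourier transform $\widehat F(\eta)$ into components parallel and perpendicular to $\eta$. By Plancherel's theorem, for any $\Lambda>0$,
\[
|Q(F)|\lesssim\int|\widehat F_\parallel|\,|\widehat F_\perp|\,\rd\eta\lesssim\int_{|\eta|\le\Lambda}|\widehat F|^2\,\rd\eta+\Lambda^{-1}\|\dv F\|\,\|F\|.
\]
Along a weakly null sequence in $X$, the first term on the right tends to zero, because $\Sigma$ is bounded. As $\Lambda$ is arbitrary, $Q$ tends to zero along the sequence.
\end{proof}

\begin{proposition}\label{prop:branch}
There is a bounded open interval $I\subset(-\infty,0)$ such that, in a neighbourhood of its closure, $\om$ is real analytic with $\om'<0$, and there is a real analytic family $F_k\in X$ with
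\[
m_k(F_k)=1,\qquad g_k(F_k)=0.
\]
\end{proposition}

\begin{proof}
Let $M_k$ and $J_k$ be the bounded self-adjoint operators on $X$ that represent $m_k$ and $j_k$. They are polynomials in $k$. Hence $A_k:=M_k^{-1/2}J_kM_k^{-1/2}$ is a real analytic family of self-adjoint operators, and $\om(k)$ is the top of its spectrum.

\emph{Step 1: the essential spectrum.} Let $Z=\sT_kF$. The vector $n:=-\ri\,Z\times\overline Z$ is real and satisfies $|n|\le|Z|^2$. Also $j_k(F)=\int_\Sigma e_3\cdot n\,\rd y$. Since
\[
Z=(\ri k-\tfrac12)(F,0)+(y,1)\dv F,
\]
we have $(y,1)\cdot n=-\ri(k^2+\frac14)(F_1\overline{F_2}-F_2\overline{F_1})$. So, for any constant $\gamma$,
\[
j_k(F)=\int_\Sigma\big(e_3-\gamma\,(y,1)\big)\cdot n\,\rd y+\gamma\,(k^2+\tfrac14)\,Q(F).
\]
Let $R:=\sup_\Sigma|y|$ and $\gamma:=(1+R^2)^{-1}$. Then
\[
|e_3-\gamma(y,1)|\le\om_c:=\frac R{\sqrt{1+R^2}}<1.
\]
By Lemma \ref{lem:cpt} and Weyl's theorem, the essential spectrum of $A_k$ lies in $[-\om_c,\om_c]$ for every $k$.

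\emph{Step 2: $\om(k)\to1$ as $k\to-\infty$.} Take $F=f\,(1,-\ri)$ with $0\ne f\in C_c^\infty(\Sigma)$. Then $-\ri\,\sJ(F,0)=(F,0)$ and $(\ri k)^{-1}\sT_kF\to(F,0)$. Hence $j_k(F)/m_k(F)\to1$. In particular, there is $k_1<0$ such that $\om(k)>\om_c$ for $k<k_1$. For such $k$, the number $\om(k)$ is an isolated eigenvalue of finite multiplicity.

\emph{Step 3: $\om(k)<1$ for $k<k_1$.} Otherwise a maximiser $F$ satisfies $-\ri\,\sJ\,\sT_kF=\sT_kF$. This forces $\dv F=0$ and $F=f\,(1,-\ri)$. Then $(\pa_1-\ri\pa_2)f=0$ in $\bR^2$ and $f$ has compact support, so $F=0$.

\emph{Step 4.} By Rellich's theorem \cite[II.6 and VII.1]{Kato}, near any $k<k_1$ the eigenvalues of $A_k$ close to $\om(k)$ are given by finitely many real analytic functions, with real analytic eigenvectors. So $\om$ is continuous on $(-\infty,k_1)$, and off a discrete set it agrees locally with one such function. By Steps 2 and 3, it is not non-decreasing. Hence $\om'<0$ on some interval of analyticity. We take $I$ inside that interval, and $F_k$ equal to $M_k^{-1/2}$ applied to the normalised eigenvector.
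\end{proof}

\subsection{Smoothing and detaching from the wall}

Fix a smooth probability density $\varrho$ with compact support in $\Sigma$. For $0<\delta<\frac12$ and $F\in X$, define
\[
S_\delta F:=\int\varrho(b)\,F^b\,\rd b,\qquad F^b(y):=F\Big(\frac{y-\delta b}{1-\delta}\Big),
\]
and let $S_0$ be the identity. By convexity, $(1-\delta)\overline\Sigma+\delta\supp\varrho$ is a compact subset of $\Sigma$, and it contains the support of $S_\delta F$. Also, $S_\delta$ is a dilation followed by convolution with $\delta^{-2}\varrho(\cdot/\delta)$. Therefore $S_\delta F\in C_c^\infty(\Sigma)$, the operators $S_\delta$ are uniformly bounded on $X$, and $S_\delta F\to F$ in $X$ as $\delta\to0$. Young's inequality in two dimensions gives
\begin{equation}\label{bern}
\big\|(S_\delta F,\dv S_\delta F)\big\|_{H^2(\Sigma)}+\big\|(S_\delta F,\dv S_\delta F)\big\|_{W^{1,\infty}(\Sigma)}\lesssim\delta^{-2}\|F\|_X.
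\end{equation}

The next lemma takes the place of a regularity theory for $F_k$.

\begin{lemma}\label{lem:res}
For $k\in I$, $0\le\delta<\frac12$ and $G\in X$,
\[
|g_k(S_\delta F_k,G)|\lesssim\delta^{1/2}\,\|\sT_kG\|.
\]
\end{lemma}

\begin{proof}
Let $b\in\supp\varrho$ and substitute $y=(1-\delta)y'+\delta b$. Then
\[
(\sT_kF^b)(y)=(\sT_kF)(y')+O\big(\delta\,|\dv F(y')|\big).
\]
Now $g_k(F)$ is the integral of a Hermitian form in $\sT_kF$ with constant coefficients. Hence
\[
g_k(F^b)=(1-\delta)^2g_k(F)+O\big(\delta\|F\|_X^2\big),
\]
and so $g_k(F_k^b)\lesssim\delta$. A non-negative Hermitian form is convex, so $g_k(S_\delta F_k)\lesssim\delta$ as well. The Cauchy-Schwarz inequality for $g_k$ completes the proof.
\end{proof}

\section{\bf Wave Packets as Test Functions}\label{s:pack}

Fix $a\in C_c^\infty(I;\bC)$ and constants $c_1,c_2$ such that
\[
0<c_1<-\om'(k)<c_2\qquad\text{on }\supp a.
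\]
Constants may now depend on $a,c_1,c_2$. For $0\le\delta<\frac12$, define the packet
\[
\Phi_\delta(\tau,s):=\int_Ia(k)\,e^{\ri(ks+\om(k)\tau)}\,S_\delta F_k\,\rd k\ \in X.
\]
Its size on a unit slab is measured by
\[
h(\tau,\sigma):=\Big(\sum_{i,l=0}^1\int_\sigma^{\sigma+1}\big\|\pa_\tau^i\pa_s^l\Phi_\delta(\tau,s)\big\|_X^2\,\rd s\Big)^{1/2}.
\]
We write $\sN:=\pa_\tau-\sJ$.

\begin{lemma}\label{lem:pack}
The following hold uniformly in $\delta$.
\begin{itemize}
\item[(i)] If $\tau\ge0$, $s\notin(c_1\tau,c_2\tau)$ and $i,l\le1$, then $\|\pa_\tau^i\pa_s^l\Phi_\delta(\tau,s)\|_X\lesssim(1+|s|+\tau)^{-3}$.
\item[(ii)] $\int_\bR h(\tau,\sigma)^2\,\rd\tau\lesssim1$, uniformly in $\sigma$.
\item[(iii)] If $G\in L^2(\bR;X)$ and $\pa_sG\in L^2$, then $|\ip{\sN\sT\Phi_\delta(\tau),\sT G}|\lesssim\delta^{1/2}\|\sT G\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Derivatives in $\tau$ and $s$ only multiply $a$ by smooth functions. In (i) we have $|s+\om'(k)\tau|\gtrsim|s|+\tau$ on $\supp a$. We integrate by parts three times in $k$, noting that $k\mapsto S_\delta F_k$ is smooth with values in $X$, uniformly in $\delta$.

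For (ii), use $\om$ as the variable of integration at fixed $s$. Plancherel's theorem gives
\[
\int_\bR\|\Phi_\delta(\tau,s)\|_X^2\,\rd\tau=2\pi\int_I\frac{|a|^2\,\|S_\delta F_k\|_X^2}{|\om'|}\,\rd k\lesssim1,
\]
and the derivatives are treated in the same way.

For (iii), put $\widehat G(k)=\int e^{-\ri ks}G\,\rd s$. Then
\[
\ip{\sN\sT\Phi_\delta,\sT G}=\ri\int_Ia(k)\,e^{\ri\om(k)\tau}\,g_k\big(S_\delta F_k,\widehat G(k)\big)\,\rd k.
\]
Now apply Lemma \ref{lem:res} and Plancherel's theorem in $s$.
\end{proof}

Let $\zeta$ be smooth, with $\zeta'$ supported in $(0,1)$, $\zeta(0)=0$ and $\zeta(1)=1$. For $s_0+1<\lambda\le\infty$, put
\[
\chi_\lambda(s):=\zeta(s-s_0)-\zeta(s-\lambda),\qquad r:=e^{-\lambda},
\]
where the second term is absent if $\lambda=\infty$. Define a real field $\psi_{\delta,\lambda}$ on $D$ by
\[
\psi_{\delta,\lambda}^\sharp:=\operatorname{Re}\,\sT(\chi_\lambda\Phi_\delta),
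\]
extended by zero. If $\delta>0$ and $\lambda<\infty$, it is an admissible test function in \eqref{weak}. On its support $x_3\ge r/e$, and each $x_3\pa_{x_i}$ is a combination of $\pa_s$ and $\nabla_y$ with smooth bounded coefficients. So \eqref{bern} gives
\begin{equation}\label{der}
\|\nabla\psi_{\delta,\lambda}\|_{L^\infty}\lesssim\delta^{-2}r^{-5/2},\qquad\|\Delta\psi_{\delta,\lambda}\|\lesssim\delta^{-2}r^{-2}.
\end{equation}
Put $\psi_*:=\psi_{0,\infty}$. Plancherel's theorem, the strong convergence of $S_\delta$ and Lemma \ref{lem:pack}(i) show that
\begin{equation}\label{conv}
\sup_{0\le\tau\le\lambda/c_2}\|\psi_{\delta,\lambda}(\tau)-\psi_*(\tau)\|\to0\qquad\text{as }\ \delta\to0,\ \lambda\to\infty.
\end{equation}
In particular, $\psi_*(\tau)\in H$ for $\tau\ge0$.

The key estimate says that, apart from small errors, cutting the packet off at height $r$ is felt only by the part of a flow that lies in $D_r$.

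\begin{lemma}\label{lem:key}
For $w\in H$ and $\tau\ge0$,
\[
|\ip{w,\sN\psi_{\delta,\lambda}(\tau)}|\lesssim\big(\delta^{1/2}+(1+\tau)^{-2}\big)\|w\|+h(\tau,\lambda)\,\|w\|_{L^2(D_r)},
\]
where the last term is absent if $\lambda=\infty$.
\end{lemma}

\begin{proof}
Let $G$ be given by Lemma \ref{lem:pot}, and write $\chi=\chi_\lambda$ and $\Phi=\Phi_\delta$. Applying \eqref{leib} first to $\Phi$ and then to $G$, we find
\[
\ip{\sT G,\sN\sT(\chi\Phi)}=\ip{\sT(\chi G),\sN\sT\Phi}-\ip{\chi'(G,0),\sN\sT\Phi}+\ip{\sT G,\chi'\,\sN(\Phi,0)}.
\]
By \eqref{leib} and \eqref{pot}, we have $\|\sT(\chi G)\|\lesssim\|w\|$. So Lemma \ref{lem:pack}(iii) bounds the first term on the right by $C\delta^{1/2}\|w\|$.

The other two terms are supported where $s\in(s_0,s_0+1)$ or $s\in(\lambda,\lambda+1)$. By \eqref{pot}, these two slabs contribute at most $Ch(\tau,s_0)\|w\|$ and $Ch(\tau,\lambda)\|w\|_{L^2(D_r)}$ respectively. Finally, $h(\tau,s_0)\lesssim(1+\tau)^{-2}$ by Lemma \ref{lem:pack}(i).
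\end{proof}

We can now identify the initial data that the packet detects.

\begin{lemma}\label{lem:wave}
There is $\phi_a\in H$, depending real-linearly on $a$, such that
\[
\|\psi_*(\tau)-e^{\tau\cL}\phi_a\|\lesssim(1+\tau)^{-1}\quad(\tau\ge0),\qquad\|\phi_a\|^2=\pi\|a\|_{L^2}^2.
\]
\end{lemma}

\begin{proof}
The derivative of $e^{-\tau\cL}\psi_*(\tau)$ is $e^{-\tau\cL}\cP\sN\psi_*(\tau)$. By Lemma \ref{lem:key}, its norm is $O((1+\tau)^{-2})$. So $e^{-\tau\cL}\psi_*(\tau)$ converges to a limit $\phi_a$ at the stated rate.

By Lemma \ref{lem:pack}(i), $\psi_*^\sharp-\operatorname{Re}\sT\Phi_0\to0$ in $L^2$ as $\tau\to\infty$. By Plancherel's theorem, $\|\sT\Phi_0\|^2=2\pi\|a\|^2_{L^2}$. Since $I\subset(-\infty,0)$, the function $\sT\Phi_0$ is orthogonal to its complex conjugate. This gives the norm of $\phi_a$.
\end{proof}

The exceptional subspace of Theorem \ref{thm:conc} is
\begin{equation}\label{K}
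\cK:=\big\{w\in H:\ \ip{w,\phi_a}=0\ \text{ for all }a\in C_c^\infty(I;\bC)\big\}.
\end{equation}
It is closed, and it has infinite codimension because $a\mapsto\phi_a$ is injective.

\section{\bf Proofs of the Main Theorems}\label{s:main}

\subsection{Proof of the concentration result Theorem \ref{thm:conc}}\label{ss:conc}

Let $u_0\notin\cK$, and choose $a$ such that
\[
\beta:=\ip{u_0,\phi_a}>0.
\]
Constants may depend on $u_0$. Put
\[
\lambda:=\log(1/r),\qquad\delta:=\lambda^{-3},\qquad\psi:=\psi_{\delta,\lambda}.
\]
Below, $o(1)$ refers to $r\to0$, uniformly over the parameters that satisfy \eqref{hyp} and over all energy solutions. Note that \eqref{hyp} forces $\ep,E\to0$.

By \eqref{der}, \eqref{hyp} and $\|u(\tau)\|\le\|u_0\|$,
\[
E\,|\ip{u,\Delta\psi}|+\ep\,|\ip{u\otimes u,\nabla\psi}|\lesssim\delta^{-2}\big(Er^{-2}+\ep r^{-5/2}\big)\le\lambda^{-2}.
\]
Fix $\tau_0\ge1$, take $r$ small, and let $\lambda/c_2\le T\le(\lambda+1)/c_1$. We use \eqref{weak} on $[\tau_0,T]$ together with Lemma \ref{lem:key}. Since $T(\delta^{1/2}+\lambda^{-2})\lesssim\lambda^{-1/2}$, this gives
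\[
\big|\ip{u(T),\psi(T)}-\ip{u(\tau_0),\psi(\tau_0)}\big|\lesssim\tau_0^{-1}+\lambda^{-1/2}+\int_0^Th(\tau,\lambda)\,\|u(\tau)\|_{L^2(D_r)}\,\rd\tau.
\]
By \eqref{conv} and Lemmas \ref{lem:lin} and \ref{lem:wave},
\[
\ip{u(\tau_0),\psi(\tau_0)}=\ip{e^{\tau_0\cL}u_0,\psi_*(\tau_0)}+o(1)=\beta+O(\tau_0^{-1})+o(1).
\]
As $\tau_0$ is arbitrary, we conclude that
\begin{equation}\label{flux}
\big|\ip{u(T),\psi(T)}-\beta\big|\le o(1)+C\int_0^Th(\tau,\lambda)\,\|u(\tau)\|_{L^2(D_r)}\,\rd\tau.
\end{equation}

First take $T=(\lambda+1)/c_1$. The cut-off $\chi_\lambda$ is supported in $s\le c_1T$, so $\|\psi(T)\|=o(1)$ by Lemma \ref{lem:pack}(i). Then \eqref{flux}, the Cauchy-Schwarz inequality and Lemma \ref{lem:pack}(ii) give
\[
\beta-o(1)\lesssim\Big(\int_0^T\|u(\tau)\|^2_{L^2(D_r)}\,\rd\tau\Big)^{1/2}.
\]
This proves \eqref{conc1}.

Next, given $\kappa$, use a partition of unity to choose $a$ with $\beta>0$ and with support so short that we may take $c_1/c_2\ge1-\kappa$. Take $T=\lambda/c_2$. For $\tau\le T$ we have $\lambda\ge c_2\tau$, so $h(\tau,\lambda)\lesssim\lambda^{-3}$ by Lemma \ref{lem:pack}(i). Hence \eqref{flux} gives $\ip{u(T),\psi(T)}=\beta+o(1)$.

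By Lemma \ref{lem:pack}(i) again, the part of $\psi(T)$ in $s\le(1-\kappa)\lambda\le c_1T$ has norm $o(1)$. Also $\|\psi(T)\|=\|\phi_a\|+o(1)$, by \eqref{conv} and Lemma \ref{lem:wave}. Therefore
\[
\|u(T)\|_{L^2(D_{r^{1-\kappa}})}\ge\frac{\ip{u_0,\phi_a}}{\|\phi_a\|}-o(1),
\]
which proves \eqref{conc2}. For the last statement, start from any $a\ne0$ with short support. By density, there is $u_0\in\cD$ with $\ip{u_0,\phi_a}>\sqrt\theta\,\|u_0\|\,\|\phi_a\|$. \qed

\subsection{Proofs of Theorems \ref{thm:fail} and \ref{thm:thr}}\label{ss:thr}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
Put $L:=|\log\ep|$ and $r:=\ep^{2/5}L^5$. Then
\[
\ep r^{-5/2}=L^{-25/2},\qquad Er^{-2}\le L^{-10},\qquad\log(1/r)\le L.
\]
So \eqref{hyp} holds for small $\ep$, and \eqref{conc1} holds on a time interval of length $O(L)$. As $|D_r|\lesssim r^3$ and $3-\frac6p=1+\frac4q$, H\"older's inequality gives
\[
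1\lesssim r^{1+\frac4q}\,L\,\|u\|_{L^q_\tau L^p_x}^2.
\]
Since $q\ge2$, it follows that
\[
\|u\|_{L^q_\tau L^p_x}\gtrsim\ep^{-\frac15-\frac4{5q}}L^{-8}.
\]
Changing variables, we have
\begin{equation}\label{scale}
\cS_p(U)=\ep\,E^{\frac1q-1}\,\|u\|_{L^q_\tau L^p_x},
\end{equation}
and \eqref{serrin} follows.

By \eqref{conc1}, the inequality $\|u(\tau)\|_{L^2(D_r)}\gtrsim L^{-1/2}$ holds on a set of times of positive measure. Sobolev embedding gives $\|u\|_{L^2(D_r)}\lesssim r^\alpha\|u\|_{H^\alpha}$, which proves \eqref{sob}. If $u$ vanishes on the wall, then $\|u\|_{L^2(D_r)}\lesssim r^{5/2}\|\nabla u\|_{L^\infty}$. Hence
\[
\Om^{-1}\|\nabla U\|_{L^\infty_{t,x}}=\ep\|\nabla u\|_{L^\infty_{\tau,x}}\gtrsim\ep r^{-5/2}L^{-1/2}=L^{-13}.
\]
For fixed $M$ and $\mu$, the ratio $\ep^{4/5}/E$ is a constant multiple of $\Om^{1/5}$, which gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thr}]
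In (ii) we have $\ep^{4/5}/E\ge|\log E|^{88/5}$ and $|\log\ep|\le\frac54|\log E|$. Since $1-\frac1q\ge\frac12$, the claim follows from \eqref{serrin}.

For (i), let $A$ be the Stokes operator with no-slip condition. Brown and Shen \cite{BS} proved that, in a three-dimensional bounded Lipschitz domain,
\[
\|v\|_{L^\infty}\le C\,\|\nabla v\|^{1/2}\|Av\|^{1/2}\qquad\text{for all $v$ in the domain of $A$}.
\]
We estimate the Galerkin approximations in the eigenbasis of $A$, still denoted by $u$. They satisfy $\|u\|\le1$. Put $f:=\|\nabla u\|^2$, so that $f\le\|u\|\,\|Au\|\le\|Au\|$. Testing with $Au$ gives
\[
\tfrac12f'+E\|Au\|^2\le\|Au\|+C\ep f^{3/4}\|Au\|^{3/2}\le\|Au\|+C\ep f^{1/4}\|Au\|^2.
\]
If $c_D$ is small and $f\le4/E$, then $C\ep f^{1/4}\le E/2$, and so
\[
\tfrac12f'\le\|Au\|\big(1-\tfrac12E\|Au\|\big).
\]
The right-hand side is negative when $f>2/E$. Hence $f\le2/E$ for all time, and $\|Au\|$ is locally square integrable, uniformly in the approximation. The limit is a global strong solution. By weak-strong uniqueness \cite{Ser}, it is the only no-slip Leray solution.

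For $3\le p\le6$, interpolation gives $\|u\|_{L^p}\lesssim f^{\frac14+\frac1q}$. Since $\int_0^\infty f\,\rd\tau\le1/(2E)$, we get $\|u\|_{L^q_\tau L^p_x}\lesssim E^{-\frac14-\frac1q}$. Now use \eqref{scale}.
\end{proof}

\subsection{Proof of the genericity result Theorem \ref{thm:gen}}\label{ss:gen}

For a convex container $D$ and a datum $U_0\in H$, let
\[
\mathcal I(D,U_0,\Om):=\inf_U\cS_p(U),
\]
the infimum being over no-slip Leray solutions. By Lemma \ref{lem:lsc}, this is lower semicontinuous in $(D,U_0)$.

Choose a sequence $(f_i)$ of smooth, compactly supported, div-free fields on $\bR^3$ such that, for every convex container $D$, those supported in $D$ are dense in $V$. For instance, take the union of countable dense families for all convex polyhedra with rational vertices.

Let $\mathcal G_{i,n}$ be the set of convex containers $D$ for which either $\supp f_i\not\subset\overline D$, or there are a field $g\in\cD$ and a rate $\Om>n$ with
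\begin{equation}\label{good}
\|g-f_i\|_{H^1(\bR^3)}<1/n,\qquad\mathcal I(D,g,\Om)>n.
\end{equation}
The set $\mathcal G_{i,n}$ is open. Indeed, the first alternative is an open condition. The second is open by lower semicontinuity, because a compact subset of $D$ lies in all nearby convex containers.

The set $\mathcal G_{i,n}$ is also dense. Suppose $\supp f_i\subset\overline D$. Approximate $D$ by a convex polyhedron $D'\supset\overline D$ with a unique lowest point. Arbitrarily near $f_i$ there is a test field $g$ on $D'$ that lies outside the subspace \eqref{K} for $D'$. By Theorem \ref{thm:fail}, $\mathcal I(D',g,\Om)\to\infty$ as $\Om\to\infty$. So $D'\in\mathcal G_{i,n}$.

Now let $D$ belong to the residual set $\bigcap_{i,n}\mathcal G_{i,n}$. The sets
\[
\mathcal O_n:=\big\{U_0\in V:\ \mathcal I(D,U_0,\Om)>n\ \text{ for some }\Om>n\big\}
\]
are open in $V$ and decrease with $n$. By \eqref{good}, every $f_i$ supported in $D$ lies in the closure of each $\mathcal O_n$. So each $\mathcal O_n$ is dense, and their intersection is the required residual set of data. \qed

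\appendix

\section{\bf Leray Solutions in Varying Containers}\label{s:app}

All fields in this appendix are extended by zero to $\bR^3$. The parameters $\mu>0$ and $\Om$ are fixed.

\begin{lemma}\label{lem:lsc}
Let convex containers $D_n$ converge to a convex container $D$ in the Hausdorff distance. Let $U_n$ be no-slip Leray solutions in $D_n$ with $U_n(0)\to U_0$ in $L^2(\bR^3)$. Then there is a no-slip Leray solution $U$ in $D$, with datum $U_0$, such that
\[
\cS_p(U)\le\liminf_{n\to\infty}\cS_p(U_n).
\]
\end{lemma}

\begin{proof}
Pass to a subsequence along which the lower limit is attained. A div-free field in $L^2(\bR^3)$ that is supported in $\overline D$ belongs to $H$. To see this, contract it towards an interior point of $D$ and mollify. For the same reason, such a field belongs to $V$ if it is in $H^1(\bR^3)$. In particular, every weak limit point of $U_n(t)$ lies in $H$.

Each $\varphi\in\cD$ is supported in $D_n$ for large $n$. By the weak formulation, the functions $t\mapsto\ip{U_n(t),\varphi}$ are then uniformly Lipschitz. So, along a further subsequence, $U_n(t)\rightharpoonup U(t)$ in $L^2(\bR^3)$ for every $t$, where $U$ is weakly continuous with values in $H$.

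The $U_n$ are supported in a fixed ball. Hence their spatial mollifications at a fixed scale $\eta$ converge strongly in $L^2((0,T)\times\bR^3)$ for each $T$. By the energy inequality, these mollifications differ from $U_n$ by $O(\eta)$ in the same norm, uniformly in $n$. Therefore $U_n\to U$ strongly in that space, and we may pass to the limit in the weak formulation. The energy inequality for $U$, the inclusion $U\in L^2(0,\infty;V)$ and the bound on $\cS_p(U)$ follow from weak lower semicontinuity.
\end{proof}

\end{document}
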